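\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,microtype}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xurl}
\usepackage[unicode,hidelinks]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cdf}{\mathsf N}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\NS}{NS}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]
\title[Majority or tribes]
{Majority or tribes: the most informative bit\\ with small influences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
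We determine, to first order and uniformly in the noise rate $p$, the least
conditional entropy and the least noise sensitivity of a balanced Boolean
function whose influences are at most $\tau\to0$. The optimum is always
achieved by majority or by tribes. For noise sensitivity it is
$\min\{\pi^{-1}\arccos(1-2p),\,p\log(1/\tau)\}$, so majority becomes
stablest at noise rate $4/(\pi\log\tau)^2$. This one formula contains the
Majority is Stablest theorem and the Kahn--Kalai--Linial theorem, each with
its sharp constant.
\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction}\label{sec:introduction}

Which one-bit summary of many fair bits best survives noise, if no single
bit is allowed to matter much? Without the restriction, the best summary is
a dictator. With it, the known answers point in two directions. Majority is
best at a fixed noise rate, whereas tribes does far better against very
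rare errors. We answer the question at all noise rates at once.

Let $X$ be uniform on $\{-1,1\}^n$, and obtain $Y$ by flipping its
coordinates independently with probability $0<p\le1/2$. A function
$f:\{-1,1\}^n\to\{0,1\}$ is called \emph{Boolean}, and it is
\emph{balanced} if $\E f=1/2$. We measure the damage done by the noise in
two ways. One is the conditional entropy $H(f(X)\mid Y)$. For balanced $f$
the mutual information $I(f(X);Y)$ is $\log2$ minus this quantity, where
logarithms are natural unless a base is shown. The other is the \emph{noise
sensitivity} $\NS_p(f)=\PP(f(X)\ne f(Y))$. The \emph{influence} $\Inf_i(f)$
is the probability that flipping coordinate $i$ changes $f(X)$, and
$\Inf(f)=\sum_i\Inf_i(f)$ is the \emph{total influence}.

Courtade and Kumar \cite{CK} conjectured that dictators maximize the mutual
information. This is now a theorem \cite{KT,Chen,MB}, and Ky and Tran
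\cite{KTstab} proved that nearly optimal functions are close to dictators.
We study the other end of the stability problem. An increasing $f$ has
correlation $\Inf_i(f)$ with the $i$th dictator, so small influences mean
that $f$ is almost as far from the dictators as it can be.

There are two natural candidates. As the number of bits grows, the noise
sensitivity of \emph{majority} tends to $\pi^{-1}\arccos(1-2p)$, and its
conditional entropy tends to
\[
 \mathcal H_p=\E H_{\rm b}\bigl(\cdf(\rho G/\sigma)\bigr),\qquad
 \rho=1-2p,\quad \sigma=\sqrt{1-\rho^2}.
\]
Here $H_{\rm b}$ is binary entropy, $G$ is a standard normal variable, and
$\cdf$ is its distribution function. Both limits have order $\sqrt p$. The
\emph{tribes} function of Ben-Or and Linial \cite{BL} is an OR of ANDs of
disjoint blocks. When tuned to be balanced with influences at most $\tau$,
it has total influence about $\log(1/\tau)$. Its noise sensitivity is
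therefore at most about $p\log(1/\tau)$.

Each candidate has its own optimality theorem. The Majority is Stablest
theorem of Mossel, O'Donnell and Oleszkiewicz \cite{MOO} treats fixed $p$
and $\tau\to0$. It rests on Borell's Gaussian inequality \cite{Borell},
which also governs mutual information \cite{KOW}. The theorem of Kahn, Kalai
and Linial \cite{KKL} treats $p\to0$ first, and shows that tribes is optimal
up to a constant factor. Our main result joins the two and shows that no
third construction appears between them.

\begin{theorem}[Majority or tribes]\label{thm:main}
Let $\mathcal B_\tau$ be the class of balanced Boolean functions, in any
number of variables, whose influences are at most $\tau$. Put
$\Lambda=\log(1/\tau)$. As $\tau\to0$, uniformly in $0<p\le1/2$,
\begin{align}
 \inf_{f\in\mathcal B_\tau}\NS_p(f)
 &=(1+o(1))\min\Bigl\{\frac{\arccos(1-2p)}{\pi},\ p\Lambda\Bigr\},
 \label{eq:main-ns}\\
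 \inf_{f\in\mathcal B_\tau}H(f(X)\mid Y)
 &=(1+o(1))\min\Bigl\{\mathcal H_p,\
   p\Lambda\log\Bigl(2+\frac1{p\Lambda}\Bigr)\Bigr\}.
 \label{eq:main-entropy}
\end{align}
In each minimum, the first term is achieved by majority and the second by
tribes.
\end{theorem}

Theorem~\ref{thm:general} gives the corresponding result for every mean in
$(0,1)$. The two minima change branch at
\[
 p\sim\frac4{\pi^2\Lambda^2}\qquad\text{and}\qquad
 p\sim\frac{2}{\pi}\Bigl(\frac{\int_{\mathbb R}H_{\rm b}(\cdf(z))\,dz}
 {\Lambda\log\Lambda}\Bigr)^2,
\]
respectively. Between these two rates, tribes is the stablest function and
majority is the most informative one.

By \eqref{eq:main-ns}, the conclusion of Majority is Stablest holds with
relative error $o(1)$ precisely when
$\log(1/\tau)\ge(2/\pi-o(1))/\sqrt p$. For comparison, the polynomial error
bound of Eldan, Mikulincer and Raghavendra \cite{EMR} becomes useful when
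$\log(1/\tau)$ exceeds a multiple of $p^{-1}\log(1/p)$. Bourgain's theorem,
in the form of \cite{KKO}, gives the order $\sqrt p$ when $\log(1/\tau)$
exceeds a multiple of $1/p$. At the other endpoint, letting $p\to0$ in
\eqref{eq:main-ns} gives $\Inf(f)\ge(1-o(1))\log(1/\tau)$. The method of
Falik and Samorodnitsky \cite{FS} gives this with the constant $1/2$.

The question of when majority becomes stablest was posed in \cite{blog} for
increasing \emph{transitive} functions, meaning those invariant under a
transitive group of coordinate permutations.

\begin{corollary}\label{cor:transitive}
If $f$ is an increasing transitive Boolean function of $n\to\infty$ bits
and $\E f\to1/2$, then, uniformly in $p$,
\[
 \NS_p(f)\ge(1-o(1))\min\{\pi^{-1}\arccos(1-2p),\ p\log n\}.
\]
\end{corollary}

Majority achieves the first term for odd $n$, and tribes achieves the second
at the sizes for which it is defined. The transition thus occurs at
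$p\sim4/(\pi\log n)^2$.

\subsection{Method and contributions}

We divide the loss according to how uncertain the observer is. Outputs with
substantial uncertainty pay for a Gaussian perimeter. Outputs with little
uncertainty pay for pivotal edges, at the rate seen in tribes. Both payments
are expressed through one random variable $V$, the limit of a slightly
smoothed version of $f$. The first is at least the Gaussian perimeter of the
level sets of $V$. The second is at least the tribes cost of resolving the
randomness that $V$ leaves. A one-dimensional inequality
(Lemma~\ref{lem:mixing}) then shows that sharing the work between the two
mechanisms never helps.

Locating the transition requires the tribes cost with its exact constant.
This is proved in Section~\ref{sec:tribes}. After a random restriction, the
pivotal set of a typical coordinate is close in relative entropy to a
product measure. After a second restriction, the important coordinates fall
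into ordered blocks, each of which matters only on a single rare event.
Harper's inequality is sharp for such events, and we apply it block by block.

Several ideas come from earlier work. The martingale approach to influences
is that of \cite{FS}. Lemma~\ref{lem:restriction} is a form of
hypercontractivity for erasures \cite{NW}, in which we keep the deficit in
the entropic Chang inequality \cite{IMR}. The block martingale imitates Wu's
proof of a logarithmic Sobolev inequality on Poisson space \cite{Wu}.
Extracting a perimeter from the level sets of a noisy function follows
Neeman \cite{Neeman}. Two noise scales are also used in the junta theorems
of \cite{EKLM}. Our proof uses no computer calculation. It passes to limits,
so it gives no rate for the $o(1)$ terms, and it does not treat means that
tend to $0$ or $1$.

\section{Noise, profiles, and restrictions}\label{sec:preliminaries}

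This section states the classical inputs, formulates the theorem for a
general mean, and proves two lemmas used later. We follow the conventions
of \cite{OD}.

\subsection{The noise operator and classical inputs}

Write $T_\rho h(y)=\E[h(X)\mid Y=y]$ and $P_t=T_{e^{-t}}$. Let $D_ih$ be
the value of $h$ at $x_i=1$ minus its value at $x_i=-1$. Put
$\partial_i=D_i/2$ and $\nabla h=(\partial_ih)_i$. The Euclidean norm of a
vector is written $|\cdot|$, and $P_t$ acts on vector fields componentwise.
Then
\[
 \nabla P_th=e^{-t}P_t\nabla h,\qquad
 \frac{d}{dt}\|P_th\|_2^2=-2\E|\nabla P_th|^2.
\]
Given $Y=y$, the variables $(X_i-\rho y_i)/\sigma$ are orthonormal, and the
corresponding coefficients of $h(X)$ are $\sigma\partial_iT_\rho h(y)/\rho$.
For $0\le h\le1$, Bessel's inequality therefore gives
\begin{equation}\label{eq:bessel}
 \sigma^2|\nabla T_\rho h|^2\le T_\rho h\,(1-T_\rho h).
\end{equation}
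If $f$ is increasing and Boolean, then $D_if\in\{0,1\}$,
$\Inf_i(f)=\E D_if$, and $\sum_i\Inf_i(f)^2\le1$ by Parseval.

Let $\Gamma(a)=\cdf'(\cdf^{-1}(a))$ be the Gaussian isoperimetric profile,
with $\Gamma(0)=\Gamma(1)=0$. An \emph{$N$-junta} is a Boolean function of
at most $N$ coordinates.

\begin{theorem}[Classical inputs]\label{thm:inputs}
The following hold in every dimension.
\begin{enumerate}
\item[(a)] \textup{(Hypercontractivity \cite[Chapters~9--10]{OD})}
$\|P_th\|_2\le\|h\|_{1+e^{-2t}}$ and $\|P_th\|_{1+e^{2t}}\le\|h\|_2$.
\item[(b)] \textup{(Harper \cite{Harper})} A Boolean function of mean $a$
has total influence at least $2a\log_2(1/a)$.
\item[(c)] \textup{(Bobkov \cite{Bobkov}, Talagrand \cite{Talagrand})} For
$0\le h\le1$, we have $\Gamma(\E h)\le\E\Gamma(h)+\E|\nabla h|$ and
$\E|h-\E h|\le C\,\E|\nabla h|$, with $C$ absolute.
\item[(d)] \textup{(Friedgut \cite{Friedgut})} For $A,\eps>0$ there is
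$\delta>0$ such that every Boolean $f$ with $\Inf(f)\le A$ satisfies
$\E\Var(f\mid x_{\mathcal J})\le\eps$, where
$\mathcal J=\{i:\Inf_i(f)\ge\delta\}$.
\item[(e)] \textup{(Bourgain \cite{Bourgain}; see also \cite{KKO})} For
$\eps>0$ and every sufficiently small $q>0$, there is $N$ such that every
Boolean $f$ with $\NS_q(f)\le q^{3/4}$ is within $\eps$ in $L^1$ of an
$N$-junta.
\item[(f)] \textup{(Two-function Majority is Stablest
\cite[Theorem~1.14]{Mossel})} Fix $0<\rho<1$. If $0\le f,h\le1$ and all
$\|\partial_if\|_2$ and $\|\partial_ih\|_2$ tend to zero uniformly, then
\[
 \E[hT_\rho f]\le\PP\bigl(\cdf(G)\le\E f,\ \cdf(G')\le\E h\bigr)+o(1),
\]
where $G,G'$ are $\rho$-correlated standard normal variables.
\end{enumerate}
\end{theorem}

\subsection{The two profiles}

We treat both losses together. Let $(\Psi,\Psi_*)$ be one of the pairs
\[
 \Psi(a)=2a(1-a),\quad\Psi_*(a)=2a;\qquad\qquad
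 \Psi(a)=H_{\rm b}(a),\quad\Psi_*(a)=a\log(2+1/a).
\]
In each case $\Psi$ is concave and symmetric about $1/2$, and
$\Psi(a)\ge a$ for $a\le1/2$. The function $\Psi_*$ is increasing and
unbounded, and $\Psi_*(a)\sim\Psi(a)$ as $a\to0$. The loss
\[
 \mathcal L_p(f)=\E\Psi(T_\rho f),\qquad\rho=1-2p,
\]
equals $\NS_{2p(1-p)}(f)$ in the first case and $H(f(X)\mid Y)$ in the
second. Sorting the values of $f$ along each coordinate produces an
increasing function of the same mean. It increases neither the influences
\cite{KKL} nor the loss (\cite[Lemma~2]{CK} and \cite[Theorem~3.2]{LM}).

A Gaussian half-space of measure $m$ has loss
\[
 \mathcal G_p(m)=\E\Psi\Bigl(\cdf\Bigl(\frac{\rho G+\cdf^{-1}(m)}\sigma\Bigr)\Bigr).
\]
A change of variables and dominated convergence give
\begin{equation}\label{eq:gaussian-small}
 \mathcal G_p(m)\sim c_\Psi\,\sigma\,\Gamma(m)\quad(p\to0),\qquad
 c_\Psi=\int_{\mathbb R}\Psi(\cdf(z))\,dz=\int_0^1\frac{\Psi(a)}{\Gamma(a)}\,da,
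\end{equation}
locally uniformly in $m\in(0,1)$. The profile belonging to tribes is
\[
 J(a)=\ell(\max\{a,1-a\}),\qquad\ell(a)=a\log(1/a).
\]
It is concave, $1$-Lipschitz and symmetric, with a corner at $1/2$. Also
$J(a)\le2a(1-a)$.

\begin{theorem}[Arbitrary mean]\label{thm:general}
For $\eps,m_0>0$ there is $w_0$ with the following property. Let $w\ge w_0$
and $0<p\le1/2$, and let $f$ be Boolean with mean $m\in[m_0,1-m_0]$. Suppose
that either all influences of $f$ are at most $2^{-w}$, or $f$ is an
increasing transitive function of $n\ge w^22^w$ bits. Then
\[
 \mathcal L_p(f)\ge(1-\eps)\min\{\mathcal G_p(m),\ 2J(m)\Psi_*(pw)\}.
\]
\end{theorem}

The next inequality is the reason that the answer is a minimum of two terms.

\begin{lemma}[No gain from mixing]\label{lem:mixing}
If $V\in[0,1]$ is a random variable with mean $m\in(0,1)$, then
\[
 \frac1{\Gamma(m)}\int_0^1\Gamma(\PP(V>a))\,da+\frac{\E J(V)}{J(m)}\ge1.
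\]
\end{lemma}

\begin{proof}
We first check that $\Gamma/\ell$ and $J/\ell$ are nondecreasing. With
$R=\cdf'/\cdf$, the value of $\Gamma/\ell$ at $\cdf(z)$ is
$R(z)/\int_z^\infty R$. This increases because
$(\log R)''(z)=-\Var(G\mid G<z)<0$. The ratio $J/\ell$ equals one on
$[1/2,1)$. On $(0,1/2]$ it equals $j(a)/\log(1/a)$, where
$j(a)=\ell(1-a)/a\ge\log2$ and $j'(a)=(a+\log(1-a))/a^2\ge-1$. Its
logarithmic derivative is thus at least $-2+1/\ell(a)\ge e-2>0$.

The left side of the lemma is concave in the law of $V$. Every law of mean
$m$ is a mixture of laws of mean $m$ with at most two atoms, so we may
assume that $V$ has two atoms. Replace $V$ by $m+s(V-m)$. The left side is
concave in $s\ge0$ and equals one at $s=0$. It therefore suffices to treat
the largest admissible $s$, at which one atom is $0$ or $1$. Replacing $V$
by $1-V$ if necessary, we may assume that $V=y$ with probability $b$ and
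$V=0$ otherwise. Then $by=m$ and $b,y\ge m$, so the left side is
\[
 \frac{y\Gamma(b)}{\Gamma(m)}+\frac{bJ(y)}{J(m)}
 \ge\frac{y\ell(b)+b\ell(y)}{\ell(m)}=1.\qedhere
\]
\end{proof}

\subsection{Rare sets under random restrictions}

A \emph{$t$-restriction} leaves each coordinate free with probability $t$,
independently, and fixes the others at uniform random values. A
$\theta$-restriction of a $t$-restriction is a $\theta t$-restriction. Let
$\Phi(u)=\log2-H_{\rm b}((1+u)/2)$, so that $\Phi''(u)=1/(1-u^2)$ and
$\Phi(u)\ge u^2/2$.

Let $h$ be Boolean with mean $d$, and let $d(t)$ be its mean after a
$t$-restriction. When $d(t)>0$, let $\nu$ be the uniform measure on the
restricted set $\{h=1\}$. Its \emph{bias vector} is $u=\E_\nu x$, indexed by
the free coordinates. Put
\[
 k(t)=\log\frac1{d(t)},\qquad\kappa(t)=\sum_j\Phi(u_j).
\]
If $\pi$ is the product measure with means $u$, then
\begin{equation}\label{eq:deficit}
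 k(t)-\kappa(t)=D(\nu\,\|\,\pi)\ge0,
\end{equation}
where $D(\cdot\,\|\,\cdot)$ is relative entropy. Restrictions with $d(t)=0$
contribute zero to all expectations below.

\begin{lemma}\label{lem:restriction}
Let $0<2c\le t\le1$ and $\lambda(s)=c/(s-c)$. Then
\begin{equation}\label{eq:restriction}
 \E d(t)^{1+\lambda(t)}
 +\int_t^1\lambda(s)\,\E\bigl[d(s)^{1+\lambda(s)}(k(s)-\kappa(s))\bigr]\frac{ds}s
 \le d^{1+c}.
\end{equation}
In particular,
\begin{equation}\label{eq:second-moment}
 \E d(t)^2\le d^{1+t/2}.
\end{equation}
If $d\le2^{-w}$ and $0<\eps<1$, then also
\begin{equation}\label{eq:rarity}
 \E\bigl[d(t);\ d(t)\ge2^{-(1-\eps)tw}\bigr]\le2^{-\eps^2tw/4}d.
\end{equation}
\end{lemma}

\begin{proof}
For $0\le\lambda\le1$ we have
\[
 \tfrac12\bigl[(1+u)^{1+\lambda}+(1-u)^{1+\lambda}\bigr]-1
 \le\lambda(1+\lambda)\Phi(u).
\]
Indeed, both sides vanish to first order at zero. The ratio of their second
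derivatives is $\frac{1-u}2(1+u)^\lambda+\frac{1+u}2(1-u)^\lambda$, which is
at most one by Jensen's inequality.

For any function $\omega$ of the free set $Z$ of an $s$-restriction,
\[
 -s\frac{d}{ds}\E\omega(Z)
 =\E\sum_{j\in Z}\bigl[\omega(Z\setminus\{j\})-\omega(Z)\bigr].
\]
Fixing coordinate $j$ replaces $d(s)$ by $d(s)(1\pm u_j)$ with equal
probabilities. Since $-s\lambda'=\lambda(1+\lambda)$ and $\lambda\le1$ on
$[t,1]$, we obtain
\[
 -s\frac{d}{ds}\E d(s)^{1+\lambda(s)}
 \le\lambda(1+\lambda)\,\E\bigl[d(s)^{1+\lambda}(\kappa(s)-k(s))\bigr].
\]
Integrate, and use \eqref{eq:deficit} and $\lambda(1)\ge c$, to get
\eqref{eq:restriction}. The choice $c=t/2$ gives \eqref{eq:second-moment}.
For \eqref{eq:rarity}, choose $c$ with $\lambda(t)=\eps/2$. Then
$c\ge(t\eps/2)(1-\eps/2)$, and Markov's inequality applies.
\end{proof}

We will often take $h=D_iF$ for an increasing Boolean $F$. When $i$ is free,
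$d(t)$ is then the influence of $i$ in the restricted function.

\section{The tribes estimate}\label{sec:tribes}

In this section we prove an influence inequality with the constant of
tribes. The application produces a few coordinates of larger influence, so
we allow for them.

\begin{proposition}\label{prop:tribes}
Let $F$ be an increasing Boolean function. Suppose that the influences of
$F$ exceeding $2^{-w}$ have sum at most $1/w$. Then
\[
 J(\E F)\le\frac{\Inf(F)}{2w}+o(1),
\]
where $o(1)\to0$ as $w\to\infty$, uniformly in $F$.
\end{proposition}

Fix $0<\eps<1/100$. In this section $C$ denotes an absolute constant, and
$C_\eps,c_\eps$ denote positive constants that depend only on $\eps$.

\subsection{Revealing one block}

Let $J_\eps$ agree with $J$ outside $[\frac12-\eps,\frac12+\eps]$, and let
it be the parabola tangent to $J$ at both endpoints inside that interval. It
is concave, its derivative is $C_\eps$-Lipschitz, and $|J-J_\eps|\le\eps$.
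For $a,a+v\in[0,1]$,
\begin{equation}\label{eq:bregman}
 \beta(a,v):=J_\eps(a)+J_\eps'(a)v-J_\eps(a+v)
 \le\min\{(1+5\eps)|v|,\ C_\eps v^2\}.
\end{equation}
To check the first bound, assume by symmetry that $v>0$. Concavity gives
$\beta(a,v)/v\le\beta(a,1-a)/(1-a)$. The right side equals one for
$a\le\frac12-\eps$. For $a\ge\frac12+\eps$ it equals
$\log(1/a)/(1-a)-1\le1$. In between, it is at most
$(\frac12+\eps)/(\frac12-\eps)$, because $\beta(a,1-a)$ is nonincreasing
in $a$.

The next lemma treats a block that matters mainly on a rare event.

\begin{lemma}\label{lem:block}
Let $K$ be sufficiently large in terms of $\eps$. Let $F$ be increasing and
Boolean, let $B$ be a set of coordinates, and put $s_B=\sum_{i\in B}D_iF$.
If $R$ is a subset of the cube with $\PP(R)\le2^{-(1-6\eps)K}$, then
\[
 J_\eps(\E F)-\E J_\eps(\E[F\mid x_B])
 \le\frac{1+C\eps}{2K}\,\E s_B+C\,\E[s_B\one_{R^c}].
\]
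\end{lemma}

\begin{proof}
Put $v=\E[F\mid x_B]-\E F$. The left side equals
$\E\beta(\E F,v)\le2\E|v|$. Theorem~\ref{thm:inputs}(c) and Cauchy--Schwarz
give, for an absolute $C_0$,
\[
 \E|v|\le C_0\E\sqrt{s_B}
 \le C_0\sqrt{\PP(R)\,\E s_B}+C_0\E[s_B\one_{R^c}].
\]
We are done if $\E|v|\le K^{-2}\E s_B$ or
$\E|v|\le2C_0\E[s_B\one_{R^c}]$. Otherwise the display gives
$\E|v|\le4C_0^2K^2\PP(R)$. For $a\ge K^{-2}$, the sets $\{v>a\}$ and
$\{v\le-a\}$ then have measure at most $2^{-(1-7\eps)K}$. Apply Harper's
inequality to these sets and integrate over $a$:
\[
 \E s_B=\sum_{i\in B}\E|D_iv|\ge2(1-7\eps)K\,\E(|v|-K^{-2})_+.
\]
By \eqref{eq:bregman},
$\beta(\E F,v)\le(1+6\eps)(|v|-K^{-2})_++C_\eps K^{-2}|v|$. Take
expectations and use $\E|v|\le C_0\E s_B$.
\end{proof}

\subsection{Two restrictions}\label{sec:two-restrictions}

We now begin the proof of Proposition~\ref{prop:tribes}. As $J\le1/2$, we
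may assume that $\Inf(F)\le w$. We choose constants in the order
\[
 \eps,\quad K,\quad\delta,\quad A,\quad\xi,\quad\eta,\quad t_*.
\]
Here $K$ and $A$ are large, and $\delta,\xi,\eta,t_*$ are small, each in
terms of the constants before it. Finally $w$ is large in terms of all of
them. Put
\[
 N=\lceil\delta^{-2}\rceil,\qquad\gamma=1/N,\qquad L=N\log N.
\]

Apply Lemma~\ref{lem:restriction} to every $D_iF$ with $c=1/w$, and write
$d_i,k_i,\kappa_i,\nu_i,u_i$ for the corresponding quantities. Note that
$u_{ii}=0$. For $s\ge t_*$ we have $1/(sw)\le\lambda(s)\le2/(sw)$. Summing
\eqref{eq:restriction} over $i$, we find $t_1\in[t_*,1]$ such that, with
$W=t_1w$,
\begin{equation}\label{eq:pigeonhole}
 \sum_i\E\Bigl[d_i\,e^{-2k_i/W}\,\frac{k_i-\kappa_i}W\Bigr]
 \le\frac w{\log(1/t_*)}\qquad\text{at }t=t_1.
\end{equation}
Let $F_1$ be a $t_1$-restriction of $F$. From now on,
$d_i,k_i,\kappa_i,\nu_i,u_i$ refer to $F_1$. Call a free coordinate $i$
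\emph{regular} if
\[
 (1-\eps)W\log2\le k_i\le AW,\qquad k_i-\kappa_i\le\eta W.
\]
For regular $i$ we have $\kappa_i\ge(1-2\eps)W\log2$ and
$|u_i|^2\le2\kappa_i\le2AW$. Moreover, for every vector $b$,
\begin{equation}\label{eq:concentration}
 \E_{\nu_i}|b\cdot(x-u_i)|\le2|b|\sqrt{\eta W}.
\end{equation}
Indeed, by \eqref{eq:deficit}, the entropy inequality and Hoeffding's lemma,
$a$ times the left side is at most $\eta W+\log2+a^2|b|^2/2$ for all $a>0$.
Optimize over $a$, using $\eta W\ge1$.

Call an ordered pair $(i,j)$ of regular coordinates \emph{linked} if
$|u_{ij}|\ge\gamma/2$ and $|k_i-k_j|\le L$. Linked coordinates have nearly
the same bias vector.

\begin{lemma}\label{lem:linked}
For all free $i\ne j$ with $d_i>0$, we have $d_j\ge|u_{ij}|d_i$. If $(i,j)$
is linked, then
\[
 \Bigl(\sum_{l\ne i,j}(u_{il}-u_{jl})^2\Bigr)^{1/2}
 \le8e^L\gamma^{-1}\sqrt{\eta W}.
\]
\end{lemma}

\begin{proof}
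The identity $u_{ij}d_i=\frac12\E D_iD_jF_1=\E[x_iD_jF_1]$ gives the first
claim. Let $O=\{D_iD_jF_1\ne0\}$, a set that does not depend on $x_i,x_j$.
Since $|D_iD_jF_1|\le1$, a linked pair satisfies
$\PP(O)\ge\gamma d_i\ge\gamma e^{-L}d_j$. On $O$, the function $D_iF_1$
equals one for exactly one value of $x_j$, and likewise with $i,j$
exchanged. On the coordinates other than $i,j$, the uniform measure on $O$
is therefore at most $2e^L/\gamma$ times the marginal of $\nu_i$, and at
most the same multiple of the marginal of $\nu_j$. By
\eqref{eq:concentration}, its mean is within $4e^L\gamma^{-1}\sqrt{\eta W}$
of both $u_i$ and $u_j$ on these coordinates.
\end{proof}

Let $F_2$ be a $\theta$-restriction of $F_1$, where $\theta=K/W$, and let
$Z$ be its free set. Then $F_2$ is a $(K/w)$-restriction of $F$, so
$\E\Inf(F_2)=(K/w)\Inf(F)\le K$. Call $i\in Z$ \emph{active} if
$\Inf_i(F_2)\ge\delta$. There are at most $N$ active coordinates. For a
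linked pair put
\[
 \Delta_{ij}=|u_i-u_j|\,(1+|u_i|+|u_j|),
\]
where the three norms are taken over $Z\setminus\{i,j\}$ only.

\begin{lemma}\label{lem:good-event}
With probability at least $1-3\eps$, the following all hold.
\begin{enumerate}
\item[(i)] The mean conditional variance of $F_2$ given its active
coordinates is at most $\eps$.
\item[(ii)] Every active coordinate is regular.
\item[(iii)] If $(i,j)$ is linked, $i$ is active and $j\in Z$, then
$\Delta_{ij}\le\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Inf(F_2)\le K/\eps$ with probability at least $1-\eps$. Choosing
$\delta$ from Theorem~\ref{thm:inputs}(d) gives (i).

For (ii), consider first the coordinates with $k_i>AW$. By
\eqref{eq:second-moment}, applied to $D_iF_1$, the expected sum of their
squared influences in $F_2$ is at most $Ke^{-AK/2}$. For all other irregular
coordinates, the expected sum of the influences in $F_2$ is at most
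\[
 \frac K{w^2}+K2^{-\eps^2W/4}+\frac{Ke^{2A}}{\eta\log(1/t_*)}.
\]
The first term covers $\Inf_i(F)>2^{-w}$. The second covers the remaining
coordinates with $k_i<(1-\eps)W\log2$, by \eqref{eq:rarity}. The third
covers $k_i-\kappa_i>\eta W$, by \eqref{eq:pigeonhole}. An active coordinate
contributes at least $\delta^2$ to the first sum or $\delta$ to the second.
Our choice of $A$, $t_*$ and $w$ therefore gives (ii) with probability at
least $1-\eps$.

For (iii), condition on $F_1$. Lemma~\ref{lem:linked} and Cauchy--Schwarz
give $\E\Delta_{ij}\le C_*\sqrt\eta$, where $C_*$ depends only on $K$,
$\delta$ and $A$. Each $i$ is linked to at most $8AW/\gamma^2$ coordinates
$j$. Given $Z$, the mean of $\Inf_i(F_2)$ is $d_i$, and $\Delta_{ij}$ does
not depend on whether $i,j\in Z$. Removing the conditioning, we get
\[
 \E\sum_{\substack{i,j\in Z\\(i,j)\text{ linked}}}\Inf_i(F_2)\Delta_{ij}
 \le K\cdot8AK\gamma^{-2}\cdot C_*\sqrt\eta.
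\]
This is at most $\eps\delta\xi$ for small $\eta$. Markov's inequality
gives (iii).
\end{proof}

Next we attach a rare event to each regular coordinate $i$. Put
\[
 \psi_{il}(x)=\log\bigl(1+(1-\eps)u_{il}x_l\bigr),\qquad
 \Sigma_i=\sum_{l\in Z}\psi_{il}.
\]
Under the uniform measure, the variables $e^{\psi_{il}}$ are independent and
have mean one. Large values of $\Sigma_i$ are therefore rare. On the pivotal
set of $i$, however, they are typical. To state this, define
\[
 \mathsf{Bad}=\sum_{i\in Z\text{ regular}}
 \PP\bigl(D_iF_2=1,\ \Sigma_i<(1-5\eps)K\log2\bigr),
\]
with probabilities taken on the cube of $F_2$.

\begin{lemma}\label{lem:bad}
We have $\E\,\mathsf{Bad}\le\eps$.
\end{lemma}

\begin{proof}
Fix $F_1$ and a regular $i$. Draw $x\sim\nu_i$ and, independently, the set
$Z\setminus\{i\}$. Concavity of the logarithm gives
$\E_{\nu_i}\psi_{il}\ge(1-\eps)\Phi(u_{il})$. Also
$|\psi_{il}|\le C_\eps|u_{il}|$. Hence $\sum_l\psi_{il}$, summed over all
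free coordinates of $F_1$, is an affine function of $x$ whose linear part
has norm at most $C_\eps\sqrt{\kappa_i}$. By \eqref{eq:concentration}, it is
at least $(1-2\eps)\kappa_i$ except with probability $C_\eps\sqrt\eta$.

For such an $x$, the variable $\Sigma_i$ is a sum of independent terms
bounded by $C_\eps$. Its mean is at least $(1-2\eps)\theta\kappa_i$ and its
variance is at most $C_\eps\theta\kappa_i$. Since
$\theta\kappa_i\ge(1-2\eps)K\log2$, Bernstein's inequality gives
\[
 \Sigma_i\ge(1-3\eps)\theta\kappa_i\ge(1-5\eps)K\log2
\]
except with probability $e^{-c_\eps K}$. Weighting by $\theta d_i$ and
summing, we obtain
$\E\,\mathsf{Bad}\le K(e^{-c_\eps K}+C_\eps\sqrt\eta)\le\eps$.
\end{proof}

\subsection{Ordering the blocks}

\begin{proof}[Proof of Proposition~\ref{prop:tribes}]
Suppose that (i)--(iii) of Lemma~\ref{lem:good-event} hold. On the active
coordinates, draw an arc $i\to j$ when $|u_{ij}|\ge\gamma$. Call the
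strongly connected components \emph{blocks}. Order them so that no arc leads
to an earlier block.

We claim that any two members $i,j$ of a block are linked. By
Lemma~\ref{lem:linked}, an arc $l\to l'$ forces $k_{l'}\le k_l+\log N$.
Hence $|k_i-k_j|\le L$ within a block, and every arc inside a block is a
linked pair. Take a simple path $i=l_0\to\dots\to l_s=j$ inside the block.
We have $|u_{l_{s-1}j}|\ge\gamma$. By (iii), the $j$th entry of the bias
vector changes by at most $\xi$ along each earlier arc. Thus
$|u_{ij}|\ge\gamma-N\xi\ge\gamma/2$, which proves the claim.

For each block $B$, choose $i_0\in B$. Let $Z_B$ be the set $Z$ with all
earlier blocks removed, and put
\[
 R_B=\Bigl\{\sum_{l\in Z_B}\psi_{i_0l}\ge(1-6\eps)K\log2\Bigr\}.
\]
This event is independent of the earlier blocks, and
$\PP(R_B)\le2^{-(1-6\eps)K}$ by Markov's inequality.

We compare $R_B$ with the events in Lemma~\ref{lem:bad}. A coordinate $l$ in
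an earlier block has $|u_{i_0l}|<\gamma$. These coordinates together
contribute at most $N\gamma=1$ to $\Sigma_{i_0}$. Now let
$i\in B\setminus\{i_0\}$. We can write $\psi_{il}=a(u_{il})+b(u_{il})x_l$
with functions $a,b$ satisfying
\[
 |b(u)-b(u')|\le C_\eps|u-u'|,\qquad
 |a(u)-a(u')|\le C_\eps|u-u'|(|u|+|u'|).
\]
The terms of $\Sigma_i-\Sigma_{i_0}$ with $l\ne i,i_0$ therefore have a sum
whose $L^1$ norm is at most $C_\eps\Delta_{ii_0}\le C_\eps\xi$. The two
remaining terms are bounded by $C_\eps$. As $K$ is large, the inequality
$\Sigma_i\ge(1-5\eps)K\log2$ implies $R_B$ outside a set of measure
$C_\eps\xi$. With $s_B=\sum_{i\in B}D_iF_2$, it follows that
\[
 \sum_B\E[s_B\one_{R_B^c}]\le\mathsf{Bad}+NC_\eps\xi\le\mathsf{Bad}+\eps.
\]

Reveal the blocks in order, and apply Lemma~\ref{lem:block} to each one
conditionally on the earlier blocks. The left sides telescope. By (i) and
$J(a)\le2a(1-a)$, the final conditional mean $M$ satisfies
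$\E J_\eps(M)\le3\eps$. Writing $M_2$ for the mean of $F_2$, we obtain
\[
 J(M_2)\le\frac{1+C\eps}{2K}\Inf(F_2)+C(\mathsf{Bad}+\eps).
\]
This holds with probability at least $1-3\eps$. Averaging over the
restrictions and using Lemma~\ref{lem:bad} gives
$\E J(M_2)\le\Inf(F)/(2w)+C\eps$.

It remains to compare $M_2$ with $\E F$. Fourier expansion and
\eqref{eq:second-moment} give
\[
 \Var(M_2)=\sum_{S\ne\varnothing}\Bigl(1-\frac Kw\Bigr)^{|S|}\widehat F(S)^2
 =\frac14\sum_i\int_{K/w}^1\E d_i(t)^2\,dt
 \le\frac1w+w\int_{K/w}^12^{-tw/2}\,dt.
\]
This is at most $\eps^2$ for large $K$ and $w$. As $J$ is $1$-Lipschitz,
$J(\E F)\le\Inf(F)/(2w)+C\eps$. Since $\eps$ is arbitrary, the proposition
follows.
\end{proof}

\section{Separating the two mechanisms}\label{sec:separation}

Until Section~\ref{sec:proof}, we consider a sequence of increasing Boolean
functions $f$, each satisfying one of the two hypotheses of
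Theorem~\ref{thm:general}. Then all influences are at most $2^{-w/2}$. We
assume that along the sequence
\begin{equation}\label{eq:regime}
 w\to\infty,\quad pw\to0,\quad\E f\to m\in(0,1),\quad
 \mathcal L_p(f)=O(\Psi(pw)),\quad\Psi(pw)=O(\sqrt p).
\end{equation}
In particular $pw^2=O(1)$ and $\sigma^2\asymp p$. Limits and $o(1)$ terms
refer to the sequence, and we pass to subsequences freely.

Let $g=T_\rho f$ be the posterior and let $r=\min\{g,1-g\}$ be the
observer's error probability. Then
\[
 \|f-g\|_2^2\le\E g(1-g)\le\E r\le\mathcal L_p(f)\to0.
\]
Fix $0<\delta<1/12$ and divide the loss into
\[
 \mathcal L'=\E[\Psi(g);\,r>\delta],\qquad
 \mathcal L''=\E[\Psi(g);\,r\le\delta].
\]
Put $t_0=w^{-3/4}$. We may assume that $P_{t_0}f$ converges in law to a
random variable $V\in[0,1]$ of mean $m$. We will bound the two terms of
Lemma~\ref{lem:mixing} by $\mathcal L'$ and $\mathcal L''$. Constants $C,c$
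may now depend on $\delta$ and on the implied constants in
\eqref{eq:regime}.

\subsection{Small and large derivatives}

Put $\zeta=2^{-w/8}$. Let $\nabla^\circ g$ be the vector $\nabla g$ with all
entries larger than $\zeta$ in absolute value replaced by zero.

\begin{lemma}\label{lem:small}
At every point of the cube,
\[
 \sigma|\nabla^\circ g|\le C\bigl(r^{3/4}+r^{1/2}\zeta^{1/3}\bigr)
 \qquad\text{and}\qquad
 \sigma|\nabla^\circ g|\le\Gamma(g)+C\sqrt\zeta.
\]
\end{lemma}

\begin{proof}
Condition on $Y=y$. Put $b=\nabla^\circ g(y)$,
$S=\sum_ib_i(X_i-\rho y_i)$ and $v=\Var S=\sigma^2|b|^2$. The summands of
$S$ are independent, centered and bounded by $2\zeta$. The calculation
before \eqref{eq:bessel} gives $\E[fS]=v/\rho\ge v$.

As $\E S=0$, we get $v\le\E[|S|\one_E]$ for an event $E$ of probability $r$.
Hence $v\le rM+\E S^4/M^3$ for all $M>0$. Use
$\E S^4\le3v^2+4\zeta^2v$ and take $M^3=6v+8\zeta^2$. This gives
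$v\le2rM$, and the first bound follows.

By the mean central limit theorem \cite{Goldstein}, $S$ can be coupled to
$\sqrt v\,G$ with $L^1$ error at most $C\zeta$. The integral of $G$ over an
event of probability $g$ is at most $\Gamma(g)$. Therefore
$v\le\sqrt v\,\Gamma(g)+C\zeta$, which gives the second bound.
\end{proof}

Large derivatives live on small sets, since
$\PP(|\partial_ig|>\zeta)\le\Inf_i(f)/\zeta^2\le2^{-w/4}$. Call a vector
field $\mathbf h$ \emph{sparse} if its $i$th component vanishes wherever
$|\partial_ig|\le\zeta$. Hypercontractivity and H\"older's inequality show
that a sparse field satisfies
\begin{equation}\label{eq:sparse}
 \E|P_t\mathbf h|^2\le2^{-(w/4)\tanh t}\,\E|\mathbf h|^2
 \le2^{-ctw}\,\E|\mathbf h|^2\qquad(0<t\le1).
\end{equation}

Put $r_0=\sqrt{pw}$. We have $\E[r;\,r\le r_0]\le Cpw$. For the quadratic
loss this is immediate from \eqref{eq:regime}. For entropy it follows from
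$\Psi(r)\ge r\log(1/r_0)$ on this event. By \eqref{eq:bessel}, we obtain
\begin{equation}\label{eq:low-high}
 \E[|\nabla g|^2;\,r\le r_0]\le Cw,\qquad
 \E[|\nabla g|;\,r>r_0]\le\frac{\E r}{\sigma\sqrt{r_0}}
 \le C\sqrt w\,(pw)^{1/4}\log\frac1{pw}.
\end{equation}

The next lemma shows that the two mechanisms act on separate scales: the
smoothed function $P_tf$ hardly changes between $t=K/w$ and $t=t_0$.

\begin{lemma}\label{lem:gap}
For fixed $q>0$, we have $\NS_{q/w}(f)\le Cq+o(1)$. For fixed $K\ge1$, the
mean $M_K$ of a $(K/w)$-restriction of $f$ satisfies
\[
 \E|M_K-P_{t_0}f(X)|^2\le C2^{-cK}+o(1),
\]
where $X$ supplies the fixed values of the restriction.
\end{lemma}

\begin{proof}
Write $\nabla g=\mathbf a+\mathbf b$, where
$\mathbf b=(\nabla g-\nabla^\circ g)\one_{r\le r_0}$. The field $\mathbf b$
is sparse, and $\E|\mathbf b|^2\le Cw$. Lemma~\ref{lem:small} and Jensen's
inequality give
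\[
 \E[|\nabla^\circ g|;\,r\le r_0]
 \le Cp^{-1/2}\bigl((pw)^{3/4}+(pw)^{1/2}\zeta^{1/3}\bigr)\le Cw^{1/4}.
\]
Together with \eqref{eq:low-high} and $pw=O(1/w)$, this gives
$\E|\mathbf a|\le Cw^{1/3}$.

For $0<t\le1$, the quantity $|\nabla P_tg|$ is at most
$|P_t\mathbf a|+|P_t\mathbf b|$, and by \eqref{eq:bessel} it is also at most
$Ct^{-1/2}$. Hence
$|\nabla P_tg|^2\le Ct^{-1/2}|P_t\mathbf a|+4|P_t\mathbf b|^2$, and
\eqref{eq:sparse} yields
\[
 \E|\nabla P_tg|^2\le Cw^{1/3}t^{-1/2}+Cw2^{-ctw}.
\]
Integrate, and use $\|f-g\|_2\to0$ and $w^{1/3}\sqrt{t_0}\to0$. For
$0\le s\le t\le t_0$ we get
\begin{equation}\label{eq:energy}
 \|P_sf\|_2^2-\|P_tf\|_2^2\le C\int_{sw}^{tw}2^{-cx}\,dx+o(1).
\end{equation}

Now $\NS_{q/w}(f)=2(\|f\|_2^2-\|P_tf\|_2^2)$, where $e^{-2t}=1-2q/w$. This
gives the first claim. For the second, put $y_S=e^{-t_0|S|}$ and
$z_S=(1-K/w)^{|S|}$. Then $z_S\ge y_S$ for large $w$, so
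\[
 \E|M_K-P_{t_0}f|^2=\sum_S(z_S-2y_Sz_S+y_S^2)\widehat f(S)^2
 \le\|P_{K/(2w)}f\|_2^2-\|P_{t_0}f\|_2^2.
\]
Apply \eqref{eq:energy} again.
\end{proof}

\subsection{Uncertain outputs pay for perimeter}

\begin{proposition}\label{prop:perimeter}
There is $\eps_\delta$, depending only on $\delta$ and $\Psi$ and tending to
zero with $\delta$, such that
\[
 \int_0^1\Gamma(\PP(V>a))\,da
 \le(1+\eps_\delta)\liminf\frac{\mathcal L'}{c_\Psi\sigma}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:gaussian-small}, there is a smooth nondecreasing $\chi$ with
$\chi(0)=0$ and $\chi(1)=1$, whose derivative is supported in
$[2\delta,1-2\delta]$ and satisfies
$\chi'\le(1+\eps_\delta)\Psi/(c_\Psi\Gamma)$. Put $h=\chi(g)$ and
$\bar h=P_{t_0}h$. Since $\chi(f)=f$, we have $\|h-f\|_2\to0$. Thus $\bar h$
also converges in law to $V$.

Write $\nabla h=\mathbf a+\mathbf b$, where $\mathbf a$ keeps the entries
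with $|\partial_ig|\le\zeta$. Then
$|\mathbf a|\le(\chi'(g)+C\zeta)|\nabla^\circ g|\one_{r>\delta}$ for large
$w$. Use the second bound of Lemma~\ref{lem:small} and
$\PP(r>\delta)\le C\sigma$ to get
\[
 \E|\mathbf a|\le(1+\eps_\delta)\frac{\mathcal L'}{c_\Psi\sigma}+o(1).
\]
The field $\mathbf b$ is sparse and $|\mathbf b|\le C|\nabla g|$. We claim
that $\E|P_{t_0}\mathbf b|\to0$. If $p\ge w^{-4}$, then
$\E|\mathbf b|^2\le Cw^4$ by \eqref{eq:bessel}, and the claim follows from
\eqref{eq:sparse}. If $p<w^{-4}$, apply \eqref{eq:sparse} to
$\mathbf b\one_{r\le r_0}$. The remaining part tends to zero in $L^1$ by
\eqref{eq:low-high}. We conclude that
\begin{equation}\label{eq:gradient}
 \E|\nabla\bar h|\le(1+\eps_\delta)\frac{\mathcal L'}{c_\Psi\sigma}+o(1).
\end{equation}

We also need an approximate chain rule. Put $s=1+e^{t_0}\in(2,4)$.
Hypercontractivity and \eqref{eq:bessel} give
\[
 \sum_i\E(\partial_i\bar h)^4\le\sum_i\|P_{t_0/2}\partial_ih\|_2^s
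 \le\frac C{t_0}\max_i\|\partial_ih\|_2^{s-2}
 \le\frac C{t_0}2^{-ct_0w}\to0.
\]
Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and
to $1$ on $[1,\infty)$. For $0<\eps<1$, put
$\Theta_a(x)=\Theta((x-a)/\eps)$. Then
\[
 |\nabla\Theta_a(\bar h)|\le\Theta_a'(\bar h)|\nabla\bar h|
 +C_\eps\Bigl(\sum_i(\partial_i\bar h)^4\Bigr)^{1/2}.
\]
Apply Bobkov's inequality to $\Theta_a(\bar h)$ and integrate over
$0\le a\le1$. For every $x$ we have $\int\Theta_a'(x)\,da\le1$ and
$\int\Gamma(\Theta_a(x))\,da\le\eps$. Hence
\[
 \int_0^1\Gamma(\E\Theta_a(\bar h))\,da\le\eps+\E|\nabla\bar h|+o(1).
\]
Insert \eqref{eq:gradient}, pass to the limit along the sequence, and then
let $\eps\to0$.
\end{proof}

\subsection{Confident outputs pay for pivotal edges}

\begin{proposition}\label{prop:edges}
We have
\[
 \E J(V)\le(1+4\delta)\liminf\frac{\mathcal L''}{2\Psi(pw)}.
\]
\end{proposition}

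\begin{proof}
We may assume that $\mathcal L''/(2\Psi(pw))$ converges to a limit $b$. Call
an edge of the cube \emph{firm} if $g\le\delta$ at one endpoint and
$g\ge1-\delta$ at the other. Let $s(y)$ be the number of firm edges at $y$.

\emph{Step 1: the loss counts firm edges.} Fix $A\ge1$. Suppose that
$g(y)\le\delta$, and choose a set $I$ of $j\le Aw$ firm directions at $y$.
For large $w$ we have $(1-p)^j\ge1-\delta$. Let $i\in I$, and let $y^i$ be
$y$ with coordinate $i$ flipped. Given $Y=y^i$, the event $X_I=y^i_I$ has
probability at least $1-\delta$. Hence $f(X)$ has conditional mean at least
$1-2\delta$ on this event. That conditional mean is the same given $Y=y$,
and then the event has probability $p(1-p)^{j-1}$. These $j$ events are
disjoint, so $r(y)\ge(1-3\delta)pj$. The case $g(y)\ge1-\delta$ is
symmetric. By concavity of $\Psi$ and $\Psi(Apw)\sim A\Psi(pw)$, we obtain
\begin{equation}\label{eq:firm}
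 \E\min\{s,Aw\}\le2w\bigl((1+4\delta)b+o(1)\bigr)
 \qquad\text{for each fixed }A.
\end{equation}

\emph{Step 2: reduction to a junta.} Fix $0<\eps<1/4$ and a large $K$. Let
$F$ be a $(K/w)$-restriction of $f$ with free set $Z$. By
Lemma~\ref{lem:gap}, for fixed $q$,
\[
 \E\NS_q(F)=\NS_{qK/w}(f)\le CKq+o(1).
\]
Choose $q$ small and apply Markov's inequality and
Theorem~\ref{thm:inputs}(e). We obtain $N=N(K)$ such that, with probability
at least $1-1/K$, the function $F$ is within $8^{-K}$ of a junta on a set
$\mathcal J\subseteq Z$ of at most $N$ coordinates. Put
$\mathcal J=\varnothing$ otherwise.

Obtain $F'$ from $F$ by fixing the coordinates in $Z\setminus\mathcal J$ at
random. It is increasing and Boolean, and we regard it as a function on the
cube of $F$. When the junta exists, $\E\|F-F'\|_1\le2\cdot8^{-K}$. Hence
\begin{equation}\label{eq:close}
 \|F-F'\|_1\le2^{-K-2}
\end{equation}
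with probability at least $1-C/K$.

Let $E=\{|f-g|>\delta\}$, a set of measure $o(1)$. Every edge on which $f$
changes is firm unless it meets $E$. Let $s_Z(y)$ count the firm edges at
$y$ with direction in $Z$. Jensen's inequality and \eqref{eq:firm} give
\begin{equation}\label{eq:junta-influence}
 \begin{split}
 \E\Inf(F')&=\E\sum_{i\in\mathcal J}\Inf_i(F)\le\E\min\{N,s_Z\}+2N\PP(E)\\
 &\le\E\min\{N,Ks/w\}+o(1)\le2K(1+4\delta)b+o(1).
 \end{split}
\end{equation}

\emph{Step 3: the junta has small influences.} Put $E'=E\cup\{s>Aw\}$. By
\eqref{eq:firm}, $\PP(E')\le C/A+o(1)$. Choose $A$ so large that, with
probability at least $1-1/K$, the set $E'$ has measure at most $2^{-K-2}$
in the cube of $F$.

Let $Q_i$ be the set of points whose $i$th edge avoids $E'$ and has
$D_if=1$. These edges are firm, so \eqref{eq:firm} gives
$\sum_i\PP(Q_i)\le Cw$. Moreover $\PP(Q_i)\le2^{-w}$. Under the first
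hypothesis of Theorem~\ref{thm:general}, this holds because
$\PP(Q_i)\le\Inf_i(f)$. Under the second, all $Q_i$ have the same measure,
which is at most $Cw/n$.

Let $q_i$ be the measure of $Q_i$ in the cube of $F$. By \eqref{eq:rarity},
\[
 \E\sum_{i\in Z}q_i\one\{q_i\ge2^{-(1-\eps)K}\}\le CK2^{-\eps^2K/4}.
\]
When \eqref{eq:close} and the bound on $E'$ hold, we have
$\Inf_i(F')\le q_i+2^{-K}$ for every $i\in Z$. For large $K$, any influence
of $F'$ above $2^{-(1-2\eps)K}$ is then at most $2q_i$, and that $q_i$ is at
least $2^{-(1-\eps)K}$. With probability at least $1-C/K$, the function $F'$
therefore satisfies the hypothesis of Proposition~\ref{prop:tribes} with
$(1-2\eps)K$ in place of $w$.

\emph{Step 4: conclusion.} Apply Proposition~\ref{prop:tribes} to $F'$ and
average. By \eqref{eq:close} and \eqref{eq:junta-influence},
\[
 \limsup\E J(M_K)\le\frac{(1+4\delta)b}{1-2\eps}+o_K(1),
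\]
where $o_K(1)\to0$ as $K\to\infty$. By Lemma~\ref{lem:gap}, the same bound
holds for $\E J(V)$. Let $K\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that the theorem fails for some $\eps,m_0$. Take a sequence of
counterexamples with $w\to\infty$, $\E f\to m$ and $p\to p_0$. By sorting,
we may assume that every $f$ is increasing.

Suppose first that $p_0>0$. Then $\|T_{1-2p}f-T_{1-2p_0}f\|_2\to0$, so we
may take $p=p_0$. The case $p_0=1/2$ is immediate. Otherwise, let $g_*$ be
the Gaussian posterior in the definition of $\mathcal G_p(m)$. For
$a,\eta>0$, apply Theorem~\ref{thm:inputs}(f) to $f$ and
$h=\min\{1,(g-a)_+/\eta\}$, where $g=T_\rho f$. This gives
\[
 \E(g-a)_+\le\E[(g-a)h]+\eta\le\E(g_*-a)_++\eta+o(1).
\]
The means of $g$ and $g_*$ agree in the limit, and $\Psi$ is a uniform limit
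of concave piecewise linear functions. Hence
$\mathcal L_p(f)\ge\mathcal G_p(m)-o(1)$, a contradiction.

Now let $p_0=0$, and write $\mathcal G=\mathcal G_p(\E f)$ and
$\mathcal T=2J(\E f)\Psi_*(pw)$. If $\mathcal T>\mathcal G$, decrease $w$
until $\mathcal T=\mathcal G$. This preserves the hypotheses and the
minimum. Since $\mathcal G\asymp\sqrt p$, the new $w$ still tends to
infinity. We may thus assume that $\mathcal T\le\mathcal G$ and
$\mathcal L_p(f)\le(1-\eps)\mathcal T$. Then \eqref{eq:regime} holds.
Combine Lemma~\ref{lem:mixing} with Propositions~\ref{prop:perimeter}
and~\ref{prop:edges} and \eqref{eq:gaussian-small}:
\[
 1\le(1+\eps_\delta+4\delta)\liminf
 \Bigl(\frac{\mathcal L'}{\mathcal G}+\frac{\mathcal L''}{\mathcal T}\Bigr)
 \le(1+\eps_\delta+4\delta)(1-\eps).
\]
This is false for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:transitive}]
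Take $w=\log_2(1/\tau)$, so that $2J(1/2)w=\Lambda$. For the quadratic loss,
put $p'=2p(1-p)$. Then $\mathcal L_p=\NS_{p'}$ and
$\mathcal G_p(1/2)=\pi^{-1}\arccos(1-2p')$. The second term in
Theorem~\ref{thm:general} is $2p\Lambda\ge p'\Lambda$. This proves the lower
bound in \eqref{eq:main-ns}. Choosing $w$ with $w^22^w=n$ instead gives the
corollary.

For entropy, $\mathcal G_p(1/2)=\mathcal H_p$. The second terms in
Theorem~\ref{thm:general} and in \eqref{eq:main-entropy} can be the smaller
ones only when $pw\to0$, and they are then asymptotically equal. This proves
the lower bound in \eqref{eq:main-entropy}.

For the upper bounds, first fix $p$ and $\tau$. By the central limit
theorem, majority on sufficiently many bits lies in $\mathcal B_\tau$ and
comes arbitrarily close to the first term of each minimum. Likewise,
threshold functions approach $\mathcal G_p(m)$.

Next let $m\le1/2$ and $k=\lceil w\rceil+3$. Let $f$ be the OR of $j$
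disjoint ANDs of width $k$, where $j$ is maximal subject to
$(1-2^{-k})^j\ge1-m$. Then $0\le m-\E f\le2^{-k}$, and each influence equals
$2^{1-k}(1-2^{-k})^{j-1}$. Consequently
\[
 \Inf(f)=(2+o(1))J(m)w.
\]
For $m=1/2$ we make $f$ exactly balanced by setting it to one on the
shortest suitable initial segment of the lexicographic order. Such a segment
is a decreasing set, so Harris's inequality shows that its measure is at
most $2^{1-k}$. Its total influence is at most two. The modified function
therefore lies in $\mathcal B_\tau$ and has total influence
$(1+o(1))\Lambda$.

Every Boolean function satisfies $\E r\le\NS_p(f)\le p\Inf(f)$. When
$pw\to0$, concavity then gives
\[
 \mathcal L_p(f)\le\Psi(p\Inf(f))=(1+o(1))\,2J(m)\Psi_*(pw).
\]
These two estimates give the second term of each minimum. Together with
complementation for $m>1/2$, the same examples show that
Theorem~\ref{thm:general} is sharp at every mean. They also show that the
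corollary is sharp: unmodified tribes is transitive with total influence
$(1+o(1))\log n$, and majority on an odd number of bits has noise
sensitivity at most $\pi^{-1}\arccos(1-2p)$ \cite[Theorem~5.18]{OD}.
\end{proof}

\end{document}
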